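\documentclass[11pt,reqno]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\ep{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}

\title{Bott integrable fluids without symmetry on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the round three-sphere carries analytic, non-vanishing steady Euler flows with a Morse-Bott Bernoulli function and no continuous symmetry. Their streamlines are dense in every regular Bernoulli torus, and almost every rotation number occurs. Thus Arnold's structure theorem has asymmetric instances on a closed space form, where there is no boundary to break the symmetry. We also show that on any closed oriented three-manifold with a fixed point free circle action, a generic invariant function is equivalent to the Bernoulli function of a steady flow for every metric in a non-empty open set. Finally, we give an explicit asymmetric Bott integrable fluid, with stagnation points, on the flat three-torus.
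\end{abstract}

\maketitle

\section{Introduction}

A vector field $X$ on a closed oriented Riemannian three-manifold $(M,g)$ describes an ideal fluid in equilibrium if
\begin{equation*}
\begin{cases}
\nabla_XX=-\nabla p,\\
\Div X=0,
\end{cases}
\end{equation*}
for some function $p$. The Bernoulli function $B=p+\frac12|X|^2$ is then a first integral. By Arnold's structure theorem \cite{Arn}, if $B$ is non-constant and analytic, or Morse-Bott, almost all of $M$ is filled by invariant tori with linear dynamics. Following \cite{C}, a non-vanishing solution of this kind will be called an \textbf{Arnold flow}.

Arnold's theorem does not produce any solution. In response to questions of Sullivan and Peralta-Salas, Cardona \cite{C} realized every admissible Morse-Bott function on a graph manifold as the Bernoulli function of an Arnold flow. The metric there is built together with the flow. Cardona, Duignan and Perrella \cite{CDP} showed that a metric adapted to a given flow generically has no Killing symmetry. Adapted metrics obey pointwise constraints, however, so these results say nothing about a metric given in advance, or about an open set of metrics.

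For a given metric, the traditional expectation is Grad's \cite{G,CDG}: integrable equilibria should come from symmetries. In Euclidean domains this is now known to fail. After the works \cite{Lo,SK,DEG}, counterexamples in solid tori were found by G\'omez-Serrano, Liehr and Taylor \cite{GLT}, Landreman \cite{La}, de Lacy and Sato \cite{LS}, and, with any knot type and slope, by Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP2}. Nilsson, Wahl\'en and Weber \cite{NWW} obtained irrational tori in a slab with a wavy wall or a free surface. The compact examples all rely on an asymmetric boundary, which is either imposed or found along with the solution. A closed manifold with a fixed metric offers no such freedom. As far as we know, the previous analytic Arnold flows on the round sphere, such as those of \cite{KKP,S}, all commute with a Killing field. Our main result is that the symmetry can break spontaneously.

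On the unit sphere $S^3\subset\mathbb C^2$, write $x=|z_2|^2$ and let $\partial_1,\partial_2$ generate the rotations of $z_1$ and $z_2$.

\begin{theorem}\label{thm:sphere}
For almost every $q>1$, the round three-sphere carries a family $X_\ep$, $0<\ep<\ep_0$, of real analytic Arnold flows with the following properties.
\begin{enumerate}
\item The critical set of the Bernoulli function $B_\ep$ consists of two non-degenerate circles.
\item An analytic volume-preserving diffeomorphism conjugates $X_\ep$ to $f_\ep(x)(\partial_1+q\partial_2)$, with $f_\ep>0$. Every streamline on a regular level of $B_\ep$ is dense in that level.
\item No non-zero Killing field, even a locally defined one, preserves $X_\ep$ or $B_\ep$. No orientation-reversing isometry takes $X_\ep$ to $\pm X_\ep$.
\end{enumerate}
\end{theorem}

Drivas, Elgindi and Ginsberg \cite{DEG} proposed to refine Grad's conjecture by asking for ergodic motion on almost every torus. Theorem \ref{thm:sphere} shows that the analogue of this statement fails on the sphere, even for analytic solutions.

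Our second result is a converse to Arnold's theorem in which the metric is not tailored to the flow. A function invariant under a circle action will be called \textbf{simple} if its critical set consists of finitely many non-degenerate orbits, with distinct critical values. Two functions are equivalent if they differ by diffeomorphisms of $M$ and of $\R$.

\begin{theorem}\label{thm:open}
Let $V$ generate a circle action without fixed points on a closed oriented three-manifold $M$, and let $B_0$ be a simple invariant function. There is a non-empty $C^\infty$-open set of metrics on $M$, each of which has a smooth Arnold flow conjugate to $V$ with Bernoulli function equivalent to $B_0$.
\end{theorem}

This covers all oriented Seifert manifolds with orientable base, and $B_0$ may have any number of saddle circles. A generic metric has no non-trivial isometry \cite{Eb}, so on these manifolds it is false that a generic metric has no integrable fluid. By Epstein's theorem \cite{Ep}, no other closed oriented three-manifold has a non-vanishing flow with all its orbits closed.

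It is remarked in \cite{EPP1} that the known steady flows on the flat three-torus are either generalized Beltrami fields or symmetric. If stagnation points are allowed, there is an elementary example that is neither.

\begin{theorem}\label{thm:torus}
Let $A>1$ be an analytic Morse function on $\R/2\pi\Z$. Then
\[
X=A(z)\sin y\,\partial_x+A(z)^{-1}\sin x\,\partial_y
\]
is a steady Euler flow on the flat torus $(\R/2\pi\Z)^3$. Its Bernoulli function is Morse-Bott, and is not preserved by any non-zero local Killing field.
\end{theorem}

The flows of Theorem \ref{thm:sphere} bifurcate from one of the symmetric solutions $f(x)(\partial_1+q\partial_2)$ of \cite{KKP}. A single Fourier mode retains a circle of symmetries, so we need a profile $f$ with two independent neutral modes. At the same time, $f$ must satisfy a stability inequality that controls the small divisors. We reconcile these requirements by bringing the profile close to marginal stability on two intervals, tuned to two rational approximations of $q$ of very different sizes.

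Several ingredients are borrowed. From \cite{EPP2} we take the formulation in which a map is deformed until the vorticity becomes invariant under a torus action, and the idea of estimating the radial displacement as a separate unknown. Our scalar equation is a spherical analogue of Newcomb's \cite{N}, and the stability inequality is the shearless form of Suydam's criterion discussed there. The bifurcation is organized as in \cite{CR}, with one parameter per mode; two-mode bifurcation with small divisors is used for water waves in \cite{NWW}. The iteration is Newton's method with an approximate inverse, as in \cite{Z}. Theorem \ref{thm:open} exploits closed streamlines, as do \cite{Lo,DEG,GLT}, and the absence of derivative loss in Lagrangian variables known from \cite{EM}. Theorem \ref{thm:torus} is a periodic relative of the equilibria with planar field lines in \cite{SK}.

\medskip
\textbf{Organization of this article.} Section \ref{sec:pre} fixes the setting and the function spaces. In Section \ref{sec:lin} we choose the symmetric flow and solve the linearized equation around it. Theorem \ref{thm:sphere} is proved in Section \ref{sec:sphere}. Sections \ref{sec:seifert} and \ref{sec:torus}, which do not depend on the previous two, prove Theorems \ref{thm:open} and \ref{thm:torus}.

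\section{Preliminaries}\label{sec:pre}

\subsection{Steady Euler equations and torus actions}
In terms of $\alpha=g(X,\cdot)$, the equations say that $X$ preserves the volume and that $\iota_Xd\alpha=-dB$. We will fix the vector field and look for a diffeomorphism $\Phi$ such that it is a solution for $G=\Phi^*g$. Its push-forward by $\Phi$ is then a solution for $g$.

When a torus acts on $M$, we denote the average of a tensor $u$ by $\bar u$, and put $\Pi u=u-\bar u$. We say that $u$ has mean zero if $\bar u=0$.

\begin{lemma}\label{lem:euler}
Let $V$ generate a one-parameter subgroup of the torus, let $f$ be an invariant function and let $\alpha=fG(V,\cdot)$. If $d\alpha$ and the volume form of $G$ are invariant, then $fV$ preserves this volume and $\iota_{fV}d\alpha=-f\,d(\bar\alpha(V))$.
\end{lemma}

\begin{proof}
The first claim holds because $Vf=0$. For the second, $d\alpha=d\bar\alpha$ and $L_V\bar\alpha=0$, so Cartan's formula applies.
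\end{proof}

\subsection{The round sphere}
Until the end of Section \ref{sec:sphere}, $g$ is the round metric, with the standard action of $T^2$. Put $z_1=\sqrt{1-x}\,e^{i\varphi_1}$, $z_2=\sqrt x\,e^{i\varphi_2}$ and $w=x(1-x)$. Then
\[
g=\frac{dx^2}{4w}+(1-x)\,d\varphi_1^2+x\,d\varphi_2^2,\qquad \mu=\tfrac12\,dx\wedge d\varphi_1\wedge d\varphi_2 .
\]
A prime denotes $\partial/\partial x$. We set
\[
V=\partial_1+q\partial_2,\qquad \theta=V^\flat=(1-x)d\varphi_1+qx\,d\varphi_2,\qquad c=q^2-1,\qquad E=|V|^2=1+cx .
\]
A complex tensor $u$ has \textbf{weight} $m\in\Z^2$ if $L_{\partial_j}u=im_ju$. In coordinate computations we omit the factor $e^{im\cdot\varphi}$. To a weight $m\ne0$ we attach the numbers
\[
n=m_1+qm_2,\qquad \nu=n/m_1,
\]
with $\nu=\infty$ if $m_1=0$. On functions of mean zero, $V^{-1}$ denotes division of each weight component by $in$.

We assume that $q>1$ satisfies:
\begin{itemize}
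\item[(D)] $|n|\ge C^{-1}|m|^{-2}$ for all $m\neq0$;
\item[(A)] there is a sequence of weights with $m_1\to+\infty$, $n<0$ and $nm_1\to0$.
\end{itemize}
Condition (D) holds almost everywhere. So does (A). Indeed, the Gauss map is mixing, so the odd partial quotients $a_{2k+1}$ of almost every $q$ are unbounded. An even convergent $p_{2k}/q_{2k}$ gives a weight $(p_{2k},-q_{2k})$ with $n<0$ and $|nm_1|<q/a_{2k+1}$.

\subsection{Analytic norms}
Let $u=\sum_j u_j$ be the expansion in spherical harmonics of degree $j$. For $0\le\delta\le1$, let $\mathcal A^k_\delta$ be the Hilbert space with norm
\[
\|u\|_{k,\delta}^2=\sum_j(1+j)^{2k}e^{2\delta j}\|u_j\|^2_{L^2}.
\]
Thus $\mathcal A^k_0=H^k$, and a function is analytic exactly when it lies in $\mathcal A^k_\delta$ for some $\delta>0$. Tensors are measured through their components in a left-invariant orthonormal frame. The fields of this frame preserve the degree, and $SO(4)$ acts on them by constant rotations. Hence $d$, $*$ and the Hodge decomposition respect the degree, and distinct weights are orthogonal. Clearly
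\begin{equation}\label{eq:cauchy}
\|u\|_{k+l,\delta-\tau}\le C\tau^{-l}\|u\|_{k,\delta},\qquad 0<\tau\le\delta .
\end{equation}
Let $I_\delta:\mathcal A^k_\delta\to H^k$ be the isometry that multiplies $u_j$ by $e^{\delta j}$.

\begin{lemma}\label{lem:norms}
Let $k\ge3$. The following hold with constants independent of $\delta$.
\begin{enumerate}
\item $\|uv\|_{k,\delta}\le C\|u\|_{k,\delta}\|v\|_{k,\delta}$.
\item If $b\in\mathcal A^k_{\delta_0}$ with $\delta_0>0$, then $I_\delta bI_\delta^{-1}\to b$ in the operator norm of $H^k$ as $\delta\to0$, uniformly for $b$ in compact sets.
\item If $b\in\mathcal A^4_{\delta_0}$ is positive, then $\re\langle bu,u\rangle_{4,\delta}\ge\frac12(\min b)\|u\|^2_{4,\delta}$ for all functions and vector fields $u$ of weight $m$, provided $\delta$ is small and $|m|$ is large. This is again uniform for $b$ in compact sets.
\item If $b=b(x)$, then $\|b'\|_{k,\delta}\le C\|b\|_{k+3,\delta}$.
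\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $l\ge j$, the product $u_lv_j$ only contains degrees between $l-j$ and $l+j$, and $\|v_j\|_\infty\le C(1+j)\|v_j\|_{L^2}$. For fixed $j$, each degree receives at most $2j+1$ contributions. Hence
\[
\Big\|\sum_{l\ge j}u_lv_j\Big\|_{k,\delta}\le C(1+j)^{3/2}e^{\delta j}\|v_j\|_{L^2}\|u\|_{k,\delta}.
\]
Sum over $j$ by Cauchy--Schwarz, and treat $l<j$ symmetrically.

(2) Multiplication by a polynomial is a finite sum of bounded operators, each shifting the degree by a fixed integer $l$. Conjugation multiplies such an operator by $e^{\delta l}$. The general case follows from (1) by density.

(3) By (2) we may take $\delta=0$, if we prove the bound with $\frac34$ in place of $\frac12$. We have $\|u\|_{4,0}=\|(1+\Delta)^2u\|_{L^2}$, with $\Delta\ge 0$ acting on components. The commutator of $(1+\Delta)^2$ with $b$ has order three. Finally $\|u\|_{3,0}\le C|m|^{-1}\|u\|_{4,0}$, since $u$ only contains degrees at least $|m|-2$.

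(4) An invariant harmonic of degree $j$ is a polynomial of degree $j/2$ in $x$. Markov's inequality gives $\|b_j'\|_{L^2}\le Cj^2\|b_j\|_{L^2}$, and $b_j'$ has degree less than $j$. Now sum over $j$.
\end{proof}

By (2), a second order operator with analytic coefficients that is invertible from $H^5$ to $H^3$ is also invertible from $\mathcal A^5_\delta$ to $\mathcal A^3_\delta$, uniformly for small $\delta$. The same holds on a fixed weight space, or on functions with zero integral.

\section{Neutral modes of symmetric flows}\label{sec:lin}

A \textbf{profile} is a smooth function $\rho:[0,1]\to[-2,0]$. It determines
\[
f=\frac1E\exp\Big(\frac1c\int_0^x\rho\Big),\qquad \ell=\frac{f'}f=\frac\rho c-\frac cE .
\]
By Lemma \ref{lem:euler}, $fV$ is a steady flow, with $B'=f(fE)'=f^2E\rho/c$. For a vector field $\xi$ we always write
\[
\eta=L_V\xi,\qquad a=dx(\xi).
\]
If $g$ is pulled back by the flow of $\xi$, the first variation of $d(fg(V,\cdot))$ is $d\beta(\xi)$, where
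\begin{equation}\label{eq:beta}
\beta(\xi)=\iota_\xi d(f\theta)+[fV,\xi]^\flat=f\big(\eta^\flat+\iota_\xi d\theta-\ell\,\theta(\xi)\,dx\big).
\end{equation}
Given a one-form $F$ and a function $\psi$, both of mean zero, we study the linear problem
\begin{equation}\label{eq:lin}
\Div\xi=0,\qquad d\beta(\xi)=\{F,\psi\}:=d\big(fF+f\,(V^{-1}\psi)\,dx\big).
\end{equation}
Our aim is to bound $(\eta,a)$ by $(F,\psi)$ with no loss, in spite of the small divisors in $V^{-1}$.

\subsection{Reduction to a scalar equation}
Fix a weight with $m_1m_2\neq0$, and put
\[
Z=m_2\partial_1-m_1\partial_2,\qquad K=|Z|^2=m_1^2x+m_2^2(1-x)>0,\qquad T=m_1x-qm_2(1-x).
\]
With $\hat E=x+q^2(1-x)$, define
\begin{align}
R&=\frac{n^2\hat E}{EK}+\frac{2n\rho T}{cK}+n\Big(\frac TK\Big)',\notag\\
P_ma&=-\Div\Big(\frac{n^2f^2}{4K}\nabla a\Big)-f^2(\rho+R)\,a,\label{eq:P}\\
\mathcal N_m(F,\psi)&=\frac n2*d\Big(\frac{f^2}KZ^\flat\wedge F\Big)+f^2\Big(\frac{m_2+qm_1}KF(Z)-\ell F(V)-\psi\Big).\label{eq:N}
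\end{align}
The operator $P_m$ is elliptic and self-adjoint on all of $S^3$. We let it act on functions of weight $m$.

\begin{lemma}\label{lem:scalar}
Let $F$, $\psi$ and $a$ be smooth of weight $m$, with $P_ma=\mathcal N_m(F,\psi)$. Define $\eta$ by
\begin{equation}\label{eq:rec}
g(\eta,Z)=(m_2+qm_1)a+F(Z),\qquad \iota_\eta\iota_Z\mu=-\tfrac n2\,da .
\end{equation}
Then $\xi=\eta/(in)$ solves \eqref{eq:lin}, and $dx(\xi)=a$.
\end{lemma}

\begin{proof}
Since $Z$ does not vanish and $da(Z)=0$, the conditions \eqref{eq:rec} define a smooth field. It suffices to check \eqref{eq:lin} for $0<x<1$. Write $F=F_0dx+F_1d\varphi_1+F_2d\varphi_2$. We have $\iota_Z\mu=-\frac12dx\wedge(m_1d\varphi_1+m_2d\varphi_2)$, so the second condition in \eqref{eq:rec} says that
\[
\xi=a\,\partial_x+b_1\partial_1+b_2\partial_2,\qquad \Div\xi=a'+im_1b_1+im_2b_2=0 .
\]
Put $S=m_1xF_1+m_2(1-x)F_2$ and define $W$ by
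\begin{equation}\label{eq:W}
nwa'+Ta+KW=-S .
\end{equation}
We claim that
\begin{equation}\label{eq:prim}
\beta(\xi)=d(-ifW)+fF+(in)^{-1}f\psi\,dx .
\end{equation}
As $d\theta=dx\wedge(q\,d\varphi_2-d\varphi_1)$, the angular components of \eqref{eq:prim} read
\begin{equation}\label{eq:ang}
in(1-x)b_1=a+m_1W+F_1,\qquad inxb_2=-qa+m_2W+F_2 .
\end{equation}
Their combination with coefficients $(m_2,-m_1)$ is the first condition in \eqref{eq:rec}. Their combination with coefficients $(m_1x,m_2(1-x))$ is \eqref{eq:W}, because $\Div\xi=0$. These combinations are independent, so \eqref{eq:ang} holds. In particular
\begin{equation}\label{eq:theta}
in\,\theta(\xi)=-ca+nW+F(V).
\end{equation}
Multiply the $dx$ component of \eqref{eq:prim} by $inw/f$. Using \eqref{eq:ang}, \eqref{eq:theta} and $E\hat E=q^2+c^2w$, it becomes
\begin{multline}\label{eq:rad}
\frac{nw}{f^2}(f^2W)'-TW+\Big(\frac{n^2}4-\frac{q^2}E-w\rho\Big)a\\
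=xF_1-q(1-x)F_2-w\big(\ell F(V)+inF_0+\psi\big).
\end{multline}
Substitute $W$ from \eqref{eq:W}, move the terms containing $S$ to the right, and multiply by $f^2/w$. By the identity $q^2K=ET^2+2ncwT+n^2w\hat E$, the left side is
\[
-n^2\Big(\frac{f^2wa'}K\Big)'+f^2\Big(\frac{n^2}{4w}-\rho-R\Big)a=P_ma .
\]
The right side is $\mathcal N_m(F,\psi)$, because
\begin{gather*}
xF_1-q(1-x)F_2-\frac{TS}K=w\,\frac{m_2+qm_1}K\,F(Z),\\
d\Big(\frac{f^2}KZ^\flat\wedge F\Big)=2\Big(\Big(\frac{f^2S}K\Big)'-if^2F_0\Big)\mu .
\end{gather*}
Hence \eqref{eq:rad} holds, and so does \eqref{eq:prim}.
\end{proof}

Suppose now that $|\nu|\le\frac12$. Then $qm_2=-(1-\nu)m_1$, so $m_1m_2\ne0$, and
\[
T=m_1\big(1-\nu(1-x)\big),\qquad q^2K=m_1^2\big(q^2x+(1-\nu)^2(1-x)\big).
\]
The coefficients in \eqref{eq:P} and \eqref{eq:N} therefore depend on $m$ only through $\nu$, and they do so analytically. Uniformly over all profiles,
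\begin{equation}\label{eq:R}
\frac{n^2}K=O(\nu^2),\qquad R=\nu q^2\Big(\frac{2\rho}{cE}-\frac c{E^2}\Big)+O(\nu^2),\qquad |R|\le C_0|\nu| .
\end{equation}
Since $|\nabla a|^2=4w|a'|^2+Kw^{-1}|a|^2$ and $w\le\frac14$, we get
\begin{equation}\label{eq:lower}
\langle P_ma,a\rangle_{L^2}\ge\int f^2\big(n^2-\rho-C_0|\nu|\big)|a|^2\mu .
\end{equation}
Fix $\nu_0\in(0,\frac12)$ with $C_0\nu_0<\frac14$ and $4q(q+1)\nu_0<c$. A weight is \textbf{neutral} if $|\nu|\le\nu_0$ and $\ker P_m\ne0$.

Weights with large $n$ can be treated directly.

\begin{lemma}\label{lem:large}
There is $N\ge1$, depending only on $q$ and on a bound for $\|\rho\|_{C^5}$, with the following property. If $\rho$ is analytic and $\delta$ is small, then for every weight with $|n|\ge N$ the problem \eqref{eq:lin} has a unique solution of that weight, and
\begin{equation}\label{eq:est}
\|\eta\|_{4,\delta}+\|a\|_{4,\delta}\le C\big(\|F\|_{4,\delta}+\|\psi\|_{4,\delta}\big),
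\end{equation}
with $C$ independent of $m$ and $\delta$.
\end{lemma}

\begin{proof}
For a one-form $\Theta$, put $\mathcal P\Theta=\Theta^\sharp+f^{-1}\nabla h$, where $h$ is chosen to make this field divergence free. By elliptic regularity, the norm of $\mathcal P$ on $H^4$ is bounded in terms of $\|\rho\|_{C^5}$. Problem \eqref{eq:lin} is equivalent to
\[
\eta=\mathcal P\Big(F+\frac1{in}\big(\psi\,dx-\iota_\eta d\theta+\ell\,\theta(\eta)\,dx\big)\Big).
\]
Choose $N$ so that the part linear in $\eta$ has norm at most $\frac14$ on $H^4$. By Lemma \ref{lem:norms}(2), its norm on $\mathcal A^4_\delta$ is at most $\frac12$ for small $\delta$. Finally, $a=dx(\eta)/(in)$.
\end{proof}

\subsection{Choice of the profile}

\begin{proposition}\label{prop:profile}
There are a polynomial profile $\rho<0$ and two linearly independent neutral weights $m^{(1)},m^{(2)}$ such that every non-zero $m$ in the lattice $\Lambda=\Z m^{(1)}+\Z m^{(2)}$ satisfies $|m|>2$, and either $|\nu|\le\nu_0$ or $|n|\ge N$.
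\end{proposition}

\begin{proof}
For $|\nu|\le\nu_0$, let $\lambda_m(\rho)$ be the lowest eigenvalue of $P_m$. It is continuous for the $L^1$ topology on profiles. Indeed, when profiles converge in $L^1$, the functions $f$ converge uniformly and the potentials converge in $L^2$, while $H^1(S^3)\subset L^4$. We use two further facts.

\emph{Stability.} By \eqref{eq:lower}, $\lambda_m(\rho)>0$ if $\max\rho<-C_0|\nu|$.

\emph{Instability.} Fix an interval $I\subset(0,1)$. For all $m$ far enough along the sequence in (A), we have $\lambda_m(\rho)<0$ for every profile that vanishes on $I$. To see this, fix a real function $a(x)\not\equiv0$ with compact support in the interior of $I$. On $I$, $f$ is a constant multiple of $1/E$. By \eqref{eq:R}, the quadratic form of $P_m$ at $a(x)e^{im\cdot\varphi}$ is a positive multiple of
\[
\int_I\frac1{E^2}\Big(\frac{n^2w}K\,a'^2+\Big(\frac{n^2}{4w}-R\Big)a^2\Big)dx
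=\nu\Big(q^2c\int_I\frac{a^2}{E^4}\,dx+O(|\nu|+|nm_1|)\Big).
\]
This is negative, because $\nu<0$ and $nm_1\to0$.

Consider the profiles $\rho_{t_1,t_2}=-1+t_1\chi_1+t_2\chi_2$, with $t_1,t_2\in[0,1]$. Here $\chi_1$ and $\chi_2$ take values in $[0,1]$, are supported in $(0,\frac12)$ and $(\frac12,1)$ respectively, and each equals $1$ on some interval. The order of the choices matters.

First fix $\chi_1$. Choose $m^{(1)}$ with $|m^{(1)}|>2$, $|\nu|\le\nu_0$ and $\lambda_{m^{(1)}}(\rho_{0,0})>0>\lambda_{m^{(1)}}(\rho_{1,0})$. Then take $t_1^*<1$ close to $1$, and $\chi_2$ with short support. By continuity we can arrange that
\begin{equation}\label{eq:face1}
\lambda_{m^{(1)}}(\rho_{0,t_2})>0>\lambda_{m^{(1)}}(\rho_{t_1^*,t_2})\qquad\text{for all }t_2\in[0,1].
\end{equation}
Now fix a value of $N$ valid for all profiles within $C^5$-distance $1$ of this family. For any $m^{(2)}$ far enough along the sequence, the two facts above and compactness give $t_2^*<1$ with
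\begin{equation}\label{eq:face2}
\lambda_{m^{(2)}}(\rho_{t_1,0})>0>\lambda_{m^{(2)}}(\rho_{t_1,t_2^*})\qquad\text{for all }t_1\in[0,t_1^*].
\end{equation}

The non-zero multiples of $m^{(1)}$ all have the same $\nu$. Any other non-zero $m\in\Lambda$ satisfies
\[
|m|\,|m^{(1)}|\ge|\det(m^{(1)},m^{(2)})|=q^{-1}\big|m_1^{(1)}n^{(2)}-n^{(1)}m_1^{(2)}\big|,
\]
and the right side tends to infinity with $m^{(2)}$. A sufficiently long weight with $|n|<N$ has $|\nu|\le\nu_0$. So we can fix $m^{(2)}$ for which $\Lambda$ is as required.

Finally, replace $\chi_1,\chi_2$ by polynomials that are very close to them in $C^5$. On the rectangle $[0,t_1^*]\times[0,t_2^*]$ we still have $-2<\rho<0$, \eqref{eq:face1} and \eqref{eq:face2}. By the Poincar\'e--Miranda theorem, the two eigenvalues have a common zero in this rectangle.
\end{proof}

From now on $\rho$ and $\Lambda$ are fixed. Let $\mathcal K$ be the set of neutral weights in $\Lambda$ with $m_2<0$. It contains $m^{(1)}$ and $m^{(2)}$, and possibly others.

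For $m\in\mathcal K$, the equation $P_ma=0$ is a real differential equation in $x$. It has a regular singular point at $0$, with exponents $\pm|m_2|/2$. So the kernel is spanned by one analytic function $a_m(x)e^{im\cdot\varphi}$, with $a_m$ real and $a_m\sim x^{|m_2|/2}$ at $0$. Let $\xi_m$ and $W_m$ be given by Lemma \ref{lem:scalar} and \eqref{eq:W}, with $F=0$ and $\psi=0$.

\begin{lemma}\label{lem:trans}
The set $\mathcal K$ is finite, and the functions $\gamma_m(x)=f^2a_m(a_m-2nW_m/c)$, $m\in\mathcal K$, are linearly independent.
\end{lemma}

\begin{proof}
By \eqref{eq:lower}, a neutral weight satisfies $n^2+\min|\rho|\le C_0|\nu|<\frac14$. Hence $|n|<\frac12$ and $m_1=n/\nu$ is bounded, so $\mathcal K$ is finite. Moreover $m_2$ determines $m_1$, as the integer nearest to $-qm_2$. By \eqref{eq:W},
\[
\lim_{x\to0}\Big|\frac{2nW_m}{c\,a_m}\Big|\le\frac{2|n|}{c|m_2|}\Big(\frac{|n|}2+q\Big)\le\frac{4q(q+1)\nu_0}c<1 .
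\]
So $\gamma_m$ vanishes at $x=0$ exactly to order $|m_2|$, and these orders are distinct.
\end{proof}

\subsection{The linearized problem}
Choose polynomials $\rho_j$, $j\in\mathcal K$, with $\int_0^1\rho_j\gamma_m\,dx=\delta_{jm}$. For $s\in\R^{\mathcal K}$ put
\[
f_s=f\exp\Big(\frac1c\sum_js_j\int_0^x\rho_j\Big),\qquad v=\sum_{m\in\mathcal K}\re\xi_m .
\]
Then $\Div v=0$ and $d\beta(v)=0$. Let $\beta_s$ be \eqref{eq:beta} with $f_s$ in place of $f$, and let $\varpi_j=\partial_{s_j}d\beta_s(v)|_{s=0}$.

Let $\Gamma\subset T^2$ be the finite group that annihilates $\Lambda$, and let $\jmath(z_1,z_2)=(\bar z_1,\bar z_2)$. A real $\Gamma$-invariant tensor is \textbf{even} if $\jmath$ preserves it, and \textbf{odd} if $\jmath$ reverses its sign. Such tensors only contain weights in $\Lambda$. The tensors $g$, $\mu$ and $v$ are even, while $V$ and $\theta$ are odd.

\begin{proposition}\label{prop:lin}
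There are $\delta_0,C>0$ and a linear map $\mathcal S:(F,\psi)\mapsto(\xi,s)$, defined for odd $F$ and even $\psi$ of mean zero in $\mathcal A^4_\delta$, $0<\delta\le\delta_0$, such that $\xi$ is even, divergence free and of mean zero, and
\begin{gather*}
d\beta(\xi)+\sum_js_j\varpi_j=\{F,\psi\},\\
\|\eta\|_{4,\delta}+\|a\|_{4,\delta}+|s|\le C\big(\|F\|_{4,\delta}+\|\psi\|_{4,\delta}\big).
\end{gather*}
\end{proposition}

\begin{proof}
By \eqref{eq:prim}, $\beta(\xi_m)=d(-ifW_m)$. Hence, modulo exact forms,
\[
\partial_{s_j}\beta_s(\xi_m)\big|_{s=0}\equiv-f\big(-iW_m+\theta(\xi_m)\big)\frac{\rho_j}c\,dx .
\]
Together with \eqref{eq:theta}, this gives
\[
\varpi_j=\{0,\psi_j\},\qquad \psi_j=\rho_j\sum_{m\in\mathcal K}\Big(a_m-\frac{2nW_m}c\Big)\cos(m\cdot\varphi).
\]
For $m\in\mathcal K$, apply $\mathcal N_m$ to the component of weight $m$ of $(F,\psi-\sum s_j\psi_j)$. We require the result to be $L^2$-orthogonal to $\ker P_m$. By parity, the coefficients $F_1$, $F_2$, $iF_0$ and $\psi$ of this component are real, so this is one real condition. By the choice of the $\rho_j$, it determines $s_m$, with the stated bound.

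It remains to solve \eqref{eq:lin} for the corrected data, weight by weight, with a uniform estimate \eqref{eq:est}. There are three cases.

(a) If $|n|\ge N$, we use Lemma \ref{lem:large}.

(b) Suppose that $|n|<N$ and that $|m|$ is large. Then $\nu$ is small, so $-f^2(\rho+R)$ has a uniform positive lower bound. Also $n^2f^2/4K$ is $\nu^2$ times a uniformly positive function. These functions form compact families in $\mathcal A^4_{\delta_0}$ for small $\delta_0$. Lemma \ref{lem:norms}(3) yields
\[
\re\langle P_ma,a\rangle_{4,\delta}\ge C^{-1}\big(\nu^2\|\nabla a\|^2_{4,\delta}+\|a\|^2_{4,\delta}\big).
\]
The first term of \eqref{eq:N} is $\nu$ times the divergence of a field of norm at most $C\|F\|_{4,\delta}$. Hence
\[
|\langle\mathcal N_m(F,\psi),a\rangle_{4,\delta}|\le C\big(\|F\|_{4,\delta}+\|\psi\|_{4,\delta}\big)\big(|\nu|\,\|\nabla a\|_{4,\delta}+\|a\|_{4,\delta}\big).
\]
The Lax--Milgram lemma solves $P_ma=\mathcal N_m(F,\psi)$ and bounds the last factor by the data. By \eqref{eq:rec},
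\[
\|\eta\|_{4,\delta}\le C\big(|\nu|\,\|\nabla a\|_{4,\delta}+\|a\|_{4,\delta}+\|F\|_{4,\delta}\big),
\]
and \eqref{eq:est} follows.

(c) Finitely many weights remain. By Proposition \ref{prop:profile}, they all have $|\nu|\le\nu_0$. For each one, the sum of $P_m$ and the projection onto its kernel is invertible from $H^5$ to $H^3$. The kernel is analytic, so the same holds from $\mathcal A^5_\delta$ to $\mathcal A^3_\delta$ for small $\delta$. The right-hand side is orthogonal to the kernel, so this inverse solves $P_ma=\mathcal N_m(F,\psi)$. Lemma \ref{lem:scalar} then gives $\xi$.

In each case the solution is unique, once we take $a\perp\ker P_m$ in (c). It is therefore independent of $\delta$ and has the right parity. We conclude by summing over the weights, which are orthogonal.
\end{proof}

\section{Arnold flows on the round sphere}\label{sec:sphere}

\subsection{The nonlinear equation}
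To a small even vector field $\zeta$ we associate the map $\Phi(z)=(z+\zeta(z))/\sqrt{1+|\zeta(z)|^2}$ of $S^3$. Put
\[
G=\Phi^*g,\qquad \Phi^*\mu=J\mu,\qquad \alpha=f_s\,G(V,\cdot),\qquad \mathcal F(\zeta,s)=(\Pi\,d\alpha,\ J-1).
\]
The first component of $\mathcal F$ is odd, exact and of mean zero. The second is even and has zero integral. Decrease $\delta_0$ so that the fixed analytic tensors above lie in $\mathcal A^{10}_{\delta_0}$. By Lemma \ref{lem:norms}(1), $\mathcal F$ is an analytic map from a ball of $\mathcal A^{10}_\delta\times\R^{\mathcal K}$ to $\mathcal A^8_\delta$, with bounds independent of $\delta\le\delta_0$. Since $\mathcal F(0,s)=0$, the same is true of
\[
\mathcal G(\ep,y,s)=\ep^{-1}\mathcal F\big(\ep(v+y),s\big)
\]
near the origin, including at $\ep=0$. We have $\mathcal G(0,0,0)=0$ and $\partial_{s_j}\mathcal G(0,0,0)=(\varpi_j,0)$.

\begin{lemma}\label{lem:step}
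There are $r,C>0$ with the following property. Let $0<\tau<\delta\le\delta_0$ and $|\ep|+\|y\|_{10,\delta}+|s|\le r$, with $y$ even, and put $\mathcal E=\|\mathcal G(\ep,y,s)\|_{8,\delta}$. Then there is a correction $(\hat y,\hat s)$, with $\hat y$ even, such that
\[
\|\hat y\|_{10,\delta-\tau}+|\hat s|\le C\tau^{-9}\mathcal E .
\]
If the right side is at most $r$, then also
\[
\|\mathcal G(\ep,y+\hat y,s+\hat s)\|_{8,\delta-\tau}\le C\tau^{-18}\mathcal E^2 .
\]
\end{lemma}

\begin{proof}
Write $\mathcal G=(\mathcal G_1,\mathcal G_2)$ and $\Omega=d\bar\alpha$, so that $d\alpha=\Omega+\ep\mathcal G_1$ and $J=1+\ep\mathcal G_2$. Since $\zeta=\Phi/(\Phi\cdot z)-z$, the variation $d\Phi(\xi)$ of $\Phi$ corresponds to a variation $\mathcal M\xi$ of $\zeta$, where the bundle map $\mathcal M$ is bounded in $\mathcal A^9_\delta$. It varies $G$ by $L_\xi G$, and hence $\alpha$ by $L_\xi\alpha+G([f_sV,\xi],\cdot)$. Therefore
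\begin{equation}\label{eq:DG}
D_{y,s}\mathcal G\,(\mathcal M\xi,\hat s)=\big(\mathcal L(\xi,\hat s),\Div\xi\big)+\ep\big(\Pi\,d\iota_\xi\mathcal G_1,\ \Div(\mathcal G_2\xi)\big),
\end{equation}
where
\[
\mathcal L(\xi,\hat s)=\Pi\,d\big(\iota_\xi\Omega+G([f_sV,\xi],\cdot)\big)+\sum_j\hat s_j\,\partial_{s_j}\mathcal G_1 .
\]

Let $\xi$ be even, divergence free and of mean zero. We claim that
\begin{equation}\label{eq:pert}
\mathcal L(\xi,\hat s)=d\beta(\xi)+\sum_j\hat s_j\varpi_j+\{F,\psi\},
\end{equation}
where $(F,\psi)=\mathcal T(\xi,\hat s)$ depends linearly on $(\xi,\hat s)$, lies in the domain of $\mathcal S$, and satisfies
\[
\|F\|_{4,\delta}+\|\psi\|_{4,\delta}\le Cr\big(\|\eta\|_{4,\delta}+\|a\|_{4,\delta}+|\hat s|\big).
\]
The point is that no norm of $\xi$ itself appears on the right. There are three contributions.

First, $\partial_{s_j}\mathcal G_1-\varpi_j$ is exact and of size $O(r)$. It contributes its coexact primitive to $fF$.

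Second, $[f_sV,\xi]=f_s\eta-f_s'aV$. So $\Pi\big(G([f_sV,\xi],\cdot)-[fV,\xi]^\flat\big)$ satisfies the required bound.

Third, the form $\Omega_1=\Omega-d(f\theta)$ is the differential of an invariant one-form, so it can be written as
\[
\Omega_1=\sigma_1(x)\,\iota_V\mu+\sigma_2(x)\,dx\wedge\theta .
\]
Wedging with $\theta$ and contracting with $V$, we find $E\sigma_1\mu=\theta\wedge\Omega_1$ and $E\sigma_2=(\bar\alpha(V)-fE)'$. By Lemma \ref{lem:norms}(4), the functions $\sigma_1$, $\sigma_1'$ and $\sigma_2$ are $O(r)$ in $\mathcal A^4_\delta$. Now $d(\iota_\xi\iota_V\mu)=-\iota_\eta\mu$. Hence $\iota_\xi\iota_V\mu=\Theta+dh$, where $\Theta$ is coexact, $\|\Theta\|_{4,\delta}\le C\|\eta\|_{4,\delta}$, and $h$ has mean zero. Evaluation on $V$ gives $h=-V^{-1}(\Theta(V))$. Also $\theta(\xi)=V^{-1}(\theta(\eta))$. Modulo exact forms we obtain
\[
\iota_\xi\Omega_1\equiv\sigma_1\Theta+\sigma_2\,a\,\theta+V^{-1}\big(\sigma_1'\,\Theta(V)-\sigma_2\,\theta(\eta)\big)\,dx .
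\]
After division by $f$, this has the form required in \eqref{eq:pert}. The claim is proved.

Choose $r$ so that $\|\mathcal T\mathcal S\|\le\frac12$. Then $\mathcal S(1+\mathcal T\mathcal S)^{-1}(F,0)$ solves $\mathcal L(\xi,\hat s)=d(fF)$ for any odd $F\in\mathcal A^4_\delta$ of mean zero.

Let $\xi_0$ be the gradient field with $\Div\xi_0=-\mathcal G_2$. The form $-\mathcal G_1-\mathcal L(\xi_0,0)$ is odd, exact and of mean zero, and its norm in $\mathcal A^4_\delta$ is at most $C\mathcal E$. So it equals $\mathcal L(\xi_1,\hat s)$ for a pair given by the previous paragraph. By (D), $\|\xi_1\|_{2,\delta}\le C\|L_V\xi_1\|_{4,\delta}$. Thus $\xi=\xi_0+\xi_1$ satisfies
\[
\big(\mathcal L(\xi,\hat s),\Div\xi\big)=-\mathcal G,\qquad \|\xi\|_{2,\delta}+|\hat s|\le C\mathcal E .
\]
Put $\hat y=\mathcal M\xi$. Applying \eqref{eq:cauchy} to both factors gives the first estimate. The new error is the sum of the last term of \eqref{eq:DG} and a second order Taylor remainder. This gives the second estimate.
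\end{proof}

\subsection{Proof of Theorem \ref{thm:sphere}}
Start from $(y,s)=(0,0)$ and $\delta=\delta_0$, where the error is $\mathcal E_0=O(\ep)$. Apply Lemma \ref{lem:step} repeatedly, with $\tau_k=2^{-k-2}\delta_0$. If $\ep$ is small, induction gives $\mathcal E_k\le2^{-20k}\mathcal E_0$, because then $C\tau_k^{-18}\mathcal E_k\le2^{-20}$. The corrections add up to $O(\ep)$, so the smallness hypotheses hold at every step. In the limit we obtain a zero of $\mathcal F$ with
\[
\zeta=\ep v+O(\ep^2)\quad\text{in }\mathcal A^{10}_{\delta_0/2},\qquad s=O(\ep).
\]
The corresponding map $\Phi_\ep$ is an analytic diffeomorphism, since it is $C^1$-close to the identity, and it preserves $\mu$.

By Lemma \ref{lem:euler}, $X_\ep=(\Phi_\ep)_*(f_sV)$ is a steady Euler flow for the round metric, with
\[
B_\ep=b_\ep(x_\ep),\qquad x_\ep=x\circ\Phi_\ep^{-1},\qquad b_\ep'=f_s\,(\bar\alpha(V))' .
\]
By Lemma \ref{lem:norms}(4), $b_\ep'$ tends uniformly on $[0,1]$ to $f^2E\rho/c<0$. The critical set of $x$ consists of two non-degenerate circles, and $q$ is irrational. This proves (1) and (2).

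A local Killing field of $S^3$ extends to a global one $Y$, and by analyticity a local symmetry extends to a global symmetry. If $Y$ preserves $X_\ep$, then $YB_\ep$ is constant, and hence zero. So in either case of (3) we have $Yx_\ep=0$. Write $Y=Y_0+Y_1$, where $Y_0$ is a constant combination of $\partial_1,\partial_2$, and $Y_1$ has weights $(\pm1,\pm1)$. These weights are not in $\Lambda$, and $x_\ep$ is $\Gamma$-invariant. Averaging over $\Gamma$ gives $Y_0x_\ep=0$, and thus also $Y_1x_\ep=0$.

The only Killing fields preserving $x$ are the combinations of $\partial_1,\partial_2$. So the linear map $Y_1\mapsto Y_1x_\ep$ is injective for $\ep=0$, and hence for small $\ep$. This shows that $Y_1=0$. On the other hand,
\[
x_\ep=x-\ep\sum_{m\in\mathcal K}a_m(x)\cos(m\cdot\varphi)+O(\ep^2)
\]
has non-zero components of the independent weights $m^{(1)}$ and $m^{(2)}$. Hence $Y_0=0$.

Finally, $\theta\wedge d\theta=-2q\mu$, so the helicity $\int\alpha\wedge d\alpha$ tends to $-2q\int f^2\mu\ne0$. An orientation-reversing isometry taking $X_\ep$ to $\pm X_\ep$ would force it to vanish. \qed

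\section{Open sets of metrics on Seifert manifolds}\label{sec:seifert}

In this section $V$ generates a $2\pi$-periodic flow on $M$, and averages refer to this circle action. There are no small divisors now, and the contraction principle is enough.

\subsection{Persistence of periodic flows}

\begin{proposition}\label{prop:persist}
Suppose that $V$ is a Killing field of $g_0$, and that $\theta=g_0(V,\cdot)$ satisfies $\kappa:=\sup|d\theta|<1$. For every metric $g$ in a $C^\infty$-neighborhood of $g_0$ there is a smooth diffeomorphism $\Phi$ such that $V$ is a steady Euler flow for $\Phi^*g$. Its Bernoulli function is invariant, and tends to $g_0(V,V)$ in $C^2$ as $g\to g_0$.
\end{proposition}

\begin{proof}
We identify vector fields and one-forms through $g_0$. We use the norms $\|u\|_k=\|(1+\Delta)^{k/2}u\|_{L^2}$, where $\Delta$ is the Hodge Laplacian of $g_0$. The action is unitary for all of them. So a field $\eta$ of mean zero equals $L_V\xi$ for a unique $\xi$ of mean zero, and $\|\xi\|_k\le\|\eta\|_k$.

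For $\eta$ small in $H^6$, let $\Phi=\exp^{g_0}\xi$ and $\alpha=(\Phi^*g)(V,\cdot)$. Let $J$ be the ratio of the volume forms of $\Phi^*g$ and $g_0$. By Lemma \ref{lem:euler} with $f=1$, we have to solve
\[
\mathcal F_g(\eta):=(\Pi\,d\alpha,\ VJ)=0 .
\]
In flow box coordinates, $V$ acts on the components of $\xi$ by $V\xi^i=\eta^i$. So $d\Phi(V)$ is a function of the point and of the values of $\xi$ and $\eta$. Locally $\alpha=\sum A_i\,d\Phi^i$, where the $A_i$ are functions of the same kind, and $d\alpha=\sum dA_i\wedge d\Phi^i$. It follows that $d\alpha$ is a smooth function of the $1$-jets of $\xi$ and $\eta$. The same holds for $VJ$. Hence $\mathcal F_g$ is a $C^1$ map from a ball of $H^6$ to $H^5$, and it depends continuously on $g$ together with its derivative. We have $\mathcal F_{g_0}(0)=0$ and
\[
D\mathcal F_{g_0}(0)\,\eta=\mathcal D\eta+(d\iota_\xi d\theta,0),\qquad \mathcal D\eta=(d\eta,\Div\eta).
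\]

Harmonic forms are invariant. So $\mathcal D$ is an isomorphism from fields of mean zero in $H^k$ onto pairs formed by a closed two-form and a function, both of mean zero, in $H^{k-1}$. The norm of its inverse does not depend on $k$. Put
\[
\mathcal C_g(\eta)=\eta-\mathcal D^{-1}\mathcal F_g(\eta).
\]
Then $-D\mathcal C_{g_0}(0)\eta$ is the coexact part of $\iota_\xi d\theta$, whence
\begin{equation}\label{eq:kappa}
\|D\mathcal C_{g_0}(0)\eta\|_0\le\kappa\|\eta\|_0,\qquad \|D\mathcal C_{g_0}(0)\eta\|_k\le\kappa\|\eta\|_k+C_k\|\eta\|_{k-1}.
\end{equation}
By interpolation, $D\mathcal C_{g_0}(0)$ is a strict contraction for the norm $\|\cdot\|_6+L\|\cdot\|_0$ when $L$ is large. So on any sufficiently small ball for this norm, $\mathcal C_g$ is a contraction of the ball to itself once $g$ is close to $g_0$. The iterates $\mathcal C_g^j(0)$ converge to a solution, which tends to zero in $H^6$ as $g\to g_0$. The Bernoulli function is the average of $|d\Phi(V)|_g^2$, so it converges as stated.

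It remains to prove smoothness, in a neighborhood of $g_0$ that does not depend on $k$. The difference $\mathcal F_g-D\mathcal F_{g_0}(0)$ is $\Pi$ applied to a smooth function of the $1$-jets of $\xi$ and $\eta$. Given $r>0$, we can shrink the ball and the neighborhood so that the derivative of this function in the jet variables is at most $r$. Differentiate it covariantly $k-1$ times, where $k\ge7$. The terms containing $k$ derivatives of $\xi$ or $\eta$ have that small derivative as their coefficient. By Sobolev embedding, the remaining terms are bounded in $L^2$ in terms of $g$ and $\|\eta\|_{k-1}$. Since $\|u\|_k=\|\nabla^ku\|_{L^2}+O(\|u\|_{k-1})$, we deduce from \eqref{eq:kappa} that
\[
\|\mathcal C_g(\eta)\|_k\le(\kappa+Cr)\|\eta\|_k+C_k(g,\|\eta\|_{k-1}),
\]
with $C$ independent of $k$. Fix $r$ with $\kappa+Cr<1$. By induction on $k$, the iterates are bounded in every $H^k$, and their limit is smooth.
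\end{proof}

\begin{remark}
For a parallel field $\kappa=0$. Hence every metric close to a flat metric on $T^3$ has a steady flow conjugate to a given periodic linear flow.
\end{remark}

\subsection{Proof of Theorem \ref{thm:open}}
After adding a constant, we may assume that $B_0>0$. Write an invariant metric for which $V$ has unit length as $g_H+\lambda^2$, where $\lambda(V)=1$ and $g_H(V,\cdot)=0$. For $t>0$ put
\[
g_0=g_H+tB_0\lambda^2 .
\]
Then $\theta=tB_0\lambda$, and $|d\theta|_{g_0}=O(\sqrt t)$. Fix $t$ so small that Proposition \ref{prop:persist} applies. For $g$ near $g_0$, the field $\Phi_*V$ is a non-vanishing steady flow. Its Bernoulli function, pulled back by $\Phi$, is $tB_1$, where $B_1$ is smooth, invariant and $C^2$-close to $B_0$.

We conclude by the path method. The functions $B_u=(1-u)B_0+uB_1$, $u\in[0,1]$, are simple, and their critical orbits vary smoothly, as one sees on slices of the action. The critical values are distinct. So there is a smooth family of compactly supported functions $h_u$ on $\R$ such that $h_u(B_u)-\partial_uB_u$ vanishes on the critical orbits of $B_u$. By non-degeneracy, Hadamard's lemma and a partition of unity, this function equals $dB_u(Y_u)$ for a smooth family of vector fields $Y_u$. The flows $\Psi_u$ of $Y_u$ and $H_u$ of $h_u$ satisfy $B_u\circ\Psi_u=H_u\circ B_0$. Hence $B_1$ is equivalent to $B_0$. \qed

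\section{A singular Arnold flow on the flat torus}\label{sec:torus}

The example of Theorem \ref{thm:torus} is a stack of different planar flows that share the same pressure. In this section $x,y,z$ are the flat coordinates.

\begin{proof}[Proof of Theorem \ref{thm:torus}]
The field is divergence free, and
\[
\nabla_XX=\sin x\cos y\,\partial_x+\cos x\sin y\,\partial_y=-\nabla(\cos x\cos y).
\]
Its Bernoulli function is
\[
B=\tfrac12\big(A^2+A^{-2}\big)-\tfrac12\psi^2,\qquad \psi=A\cos y-A^{-1}\cos x .
\]
At a critical point, either $\sin x=\sin y=0$ or $\psi=0$.

The first case gives four vertical circles, on each of which $B$ is constant. There $\psi\ne0$, since $A>1$. The Hessian of $B$ in $(x,y)$ is $-\psi\operatorname{diag}(A^{-1}\cos x,-A\cos y)$, which is non-degenerate.

In the second case $|\cos y|<1$, so $(x,\psi,z)$ are local coordinates. The function $A^2+A^{-2}$ is Morse, with the same critical points as $A$. We thus get two non-degenerate horizontal circles for each critical point of $A$. Hence $B$ is Morse-Bott.

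A local Killing field preserving $B$ extends to $\R^3$, where it preserves the lift of $B$ by analyticity. It is tangent to all the vertical critical lines, so it is a multiple of $\partial_z$. It is also tangent to the horizontal critical curves, so it vanishes.
\end{proof}

The flows of Theorem \ref{thm:sphere} have the same rotation number on all their tori, and those of Theorem \ref{thm:torus} have stagnation points. We do not know whether there are asymmetric analytic Arnold flows on the round sphere with varying rotation number, or any at all on the flat torus.

\end{document}
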